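\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\ee}{\mathbf{e}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Unique Ground States with Lebesgue Spectrum\\ for Finite-Range Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in every dimension $d\geq2$, a subshift of finite type that is minimal, uniquely ergodic, mixing of all orders, and has countable Lebesgue spectrum. Thus a nearest-neighbour potential can have a unique ground state in which all correlations decay and the diffraction is purely diffuse. This answers the question, going back to Radin and to Berend and Radin, of whether local rules can force a mixing structure. Mozes had obtained weak mixing, and Radin had obtained mixing with interactions of infinite range. The same conclusions hold for the translation action on a space of tilings of $\RR^d$ by finitely many parallelepipeds with local rules.
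\end{abstract}

\section{Introduction}

A finite list of forbidden patterns on $\ZZ^d$ defines a lattice model in which each occurrence of a forbidden pattern costs one unit of energy. The configurations of zero energy form a subshift of finite type (SFT). If it is not empty, its invariant probability measures are the ground states of the model. The ground state is therefore unique exactly when the SFT is uniquely ergodic, and in that case the local rules dictate the frequency of every pattern.

How disordered can such a ground state be? Ruelle \cite{Ruelle} asked whether there are ``turbulent crystals'', which are neither periodic nor quasiperiodic. For finite-range interactions and for tilings the problem was developed by Radin \cite{RadinBull} and by Berend and Radin \cite{BR}. A uniquely ergodic SFT has zero entropy (see \cite{RadinBull,RadinRMP}), so disorder has to be measured by the decay of correlations and by the spectrum. The question is then whether a uniquely ergodic SFT with more than one point can be mixing and, more strongly, whether its spectrum can be absolutely continuous.

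The closest results come from substitutions. Mozes \cite{Mozes} showed that a large class of substitution systems are measurably isomorphic to uniquely ergodic SFTs, which yields weakly mixing examples. Berend and Radin \cite{BR} obtained tilings without discrete spectrum. Substitution systems can have a Lebesgue component alongside a discrete one, see Frank \cite{Frank}, but they are never mixing, see Dekking and Keane \cite{DK} and Solomyak \cite{Solomyak}. Mixing was known when one of the requirements is dropped. Radin \cite{RadinRMP} found unique mixing ground states for rapidly decaying interactions of infinite range. Ledrappier's SFT \cite{Ledrappier} has zero entropy and carries a mixing measure, but it also has a dense set of periodic points.

Simulation theorems \cite{AS,DRS,DR,CGPV} realize very general subshifts as factors of SFTs. They do not settle the question, because mixing does not pass from a factor to an extension. Indeed, the usual constructions compute on a rigid hierarchy of grids, which produces eigenfunctions. To our knowledge the question has remained open in every dimension $d\geq 2$. Our main result answers it.

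\begin{theorem}\label{thm:lattice}
For every $d\geq2$ there is a minimal and uniquely ergodic $\ZZ^d$-subshift of finite type whose invariant measure is mixing of all orders and has countable Lebesgue spectrum.
\end{theorem}

In particular, an infinite minimal SFT can be topologically mixing. The proof applies equally to continuous translations.

\begin{theorem}\label{thm:tilings}
For every $d\geq2$ there are finitely many labelled parallelepipeds in $\RR^d$, and a finite list of allowed neighbourhoods, with the following property. The translation action of $\RR^d$ on the space of all tilings by translates of these tiles that obey the list is minimal, uniquely ergodic, mixing of all orders, and has countable Lebesgue spectrum.
\end{theorem}

\begin{corollary}\label{cor:potential}
For every $d\geq2$ there is a nearest-neighbour potential on a full $\ZZ^d$-shift over a finite alphabet that has a unique ground state $\nu$, which is mixing of all orders and has countable Lebesgue spectrum. The equilibrium measures converge to $\nu$ as the temperature goes to zero.
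\end{corollary}

The diffraction measure obtained by giving weights to the symbols is the spectral measure of a local function. For $\nu$ it is therefore absolutely continuous apart from the trivial peak, whatever the weights. We make no claim about the model at a fixed positive temperature, nor about tilings with infinitely many orientations, such as the pinwheel.

Our use of a controlled simulation follows the work of Barbieri, Bissacot, Dalle Vedove and Thieullen on zero-temperature chaos \cite{BBDT}, which builds on Chazottes and Hochman \cite{CH}. They design a one-dimensional sequence on recursively chosen scales, replicate it along the columns of an SFT, and bound what the simulating layers add. They then let a symbol of vanishing frequency control the system at each scale, by duplicating it to produce entropy. Our construction has three analogous steps, with two differences. First, their bound on the relative complexity of the extension is replaced by a stronger control: our extension is one-to-one almost everywhere. Second, the sparse symbols \emph{displace} the lattice instead of being duplicated. The displacements accumulate like a random walk and destroy all long-range order, including that of the grids which enforce them.

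Several other ingredients have a history. The deformed lattice is a deterministic version of Hosemann's ideal paracrystal \cite{HB}. Deformations of tiles were studied by Clark and Sadun \cite{CS}, and Gangloff and Sablik \cite{GS} used freely chosen distortions of an SFT to obtain gluing properties. For single transformations and flows, it is classical that a change of time can create mixing or Lebesgue spectrum \cite{FO,delaRue,Fayad}. Our proof of infinite multiplicity is in the spirit of Fayad, Forni and Kanigowski \cite{FFK}. The source of randomness is the fact that a binary counter is a perfect necklace \cite{ABFY}, and the hierarchy of lines is a variant of Robinson's \cite{Robinson}. The proofs below use none of these results, only standard ergodic and spectral theory.

Section 2 describes the construction, states the estimates, and deduces the theorems from them. Section 3 treats the one-dimensional sequence and the deformation. Section 4 proves the estimates on correlations. Section 5 gives the local rules.

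\section{Definitions and outline of the proof}

Fix $d\geq2$ and put $r=2d$. The group $G$ is either $\ZZ^d$ or $\RR^d$, with Haar measure $dp$ and dual group $\widehat G=\RR^d/\ZZ^d$ or $\RR^d$. We write $\ee_1,\dots,\ee_d$ for the standard basis, $\|\cdot\|$ for the maximum norm, and $e(s)=\exp(2\pi\sqrt{-1}\,s)$. The shift is $(\sigma^u\omega)(u')=\omega(u+u')$.

\begin{definition}
Let $(T^t)_{t\in G}$ be a continuous action on a compact metric space $X$ that preserves a probability measure $\nu$.
\begin{enumerate}
\item It is \emph{mixing of all orders} if, for every $q\geq2$, the law of $(T^{t_1}x,\dots,T^{t_q}x)$ under $\nu$ converges weakly to $\nu^{\otimes q}$ as $\min_{a\neq b}\|t_a-t_b\|\to\infty$.
\item The \emph{spectral measure} of $F,F'\in L^2(\nu)$ is the complex measure $\varsigma_{F,F'}$ on $\widehat G$ such that $\langle F\circ T^t,F'\rangle=\int e(\theta\cdot t)\,d\varsigma_{F,F'}(\theta)$.
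\item The action has \emph{countable Lebesgue spectrum} if its representation on the space $L^2_0(\nu)$ of functions of mean zero is a countably infinite direct sum of copies of the regular representation of $G$.
\end{enumerate}
\end{definition}

The first step of the construction is one-dimensional. Let $\OO$ be the group of $2$-adic integers and let $\OO_*=\OO\setminus\ZZ$. We write $m$ for the Haar probability measure on $\OO$ or $\OO^d$. For $z\in\OO$, let $z[j]$ be the binary digit of weight $2^j$. The \emph{level} $v(z)$ is the $2$-adic valuation of $z$, with $v(0)=\infty$.

\begin{definition}[Scales and labels]\label{def:labels}
Define
\[
h_0=4,\qquad n_k=2^{h_k-k-1},\qquad h_{k+1}=h_k+n_k,\qquad \ell_k=2^{h_k}.
\]
Let $z\neq0$ have level $k$. Its \emph{index} is the integer $0\leq\iota(z)<n_k$ such that
$z\equiv 2^k+\iota(z)2^{k+1}\pmod{\ell_k}$. Its \emph{digit}, \emph{carry} and \emph{start flag} are
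\[
\xi(z)=z[h_k+\iota(z)],\qquad
\kappa(z)=\prod_{0\leq j<\iota(z)}z[h_k+j],\qquad
\alpha(z)=\mathbf 1_{\{\iota(z)=0\}}.
\]
Put $\rho(z)=k\bmod r$. The \emph{canonical label} of $z$ is
\[
\lambda(z)=\big(z\bmod\ell_1,\ \rho(z),\ \alpha(z),\ \kappa(z),\ \xi(z)\big)
\in\mathcal L:=\ZZ/\ell_1\ZZ\times\ZZ/r\ZZ\times\{0,1\}^3.
\]
\end{definition}

In words, cut the line into \emph{blocks} at the multiples of $\ell_k$. Each block contains $n_k$ points of level $k$. Their digits spell the number of the block modulo $2^{n_k}$, least significant digit first. The label of a point of level $k$ depends only on its residue modulo $\ell_{k+1}$. An immediate induction gives
\begin{equation}\label{eq:growth}
h_k\geq 4k+4\qquad\text{and}\qquad h_k\geq2^k.
\end{equation}

Each level is periodic. However, a window of a given length contains many points whose period is much longer than the window, and their digits are exactly independent.

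\begin{lemma}\label{lem:independence}
Let $I\subset\ZZ$ be an interval of at most $\ell_k$ integers, and let $z\in\OO$ have law $m$. Conditionally on $z\bmod\ell_k$, the digits $\xi(z+x)$, for those $x\in I$ with $k\leq v(z+x)<h_k$, are independent and uniform in $\{0,1\}$.
\end{lemma}

The set of these $x$, and the level of each, are determined by $z\bmod\ell_k$. So is the event that $v(z+x)\geq h_k$ for some $x\in I$, which has probability at most $|I|/\ell_k$.

The second step enforces one copy of the sequence along each coordinate axis by local rules, with no additional freedom.

\begin{proposition}\label{prop:simulation}
There are an SFT $\Omega\subset\mathcal A^{\ZZ^d}$, maps $\lambda_1,\dots,\lambda_d\colon\mathcal A\to\mathcal L$, and a continuous surjection $\pi\colon\Omega\to\OO^d$ with $\pi(\sigma^u\omega)=\pi(\omega)+u$, such that:
\begin{enumerate}
\item for each $\omega\in\Omega$, the label $\lambda_i(\omega(u))$ depends only on $u_i$;
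\item each $z\in\OO_*^d$ has exactly one preimage $\omega_z$, and $\lambda_i(\omega_z(u))=\lambda(z_i+u_i)$;
\item $\Omega$ is minimal.
\end{enumerate}
\end{proposition}

Every invariant probability measure on $\Omega$ projects to $m$. By item 2, $\Omega$ is therefore uniquely ergodic, and as a measure space we identify it with $(\OO^d,m)$. At this stage the spectrum is purely discrete.

The third step is the deformation. Choose $s_0,\dots,s_{r-1}\in G$ of norm at most $1$ that generate a dense subgroup of $G$. For $G=\ZZ^d$ take each $\ee_i$ twice. For $G=\RR^d$ take the vectors $\ee_i$ and $\ee_i/\sqrt2$. For $A\in\mathcal A$, put
\[
E_i(A)=2d\,\ee_i+\xi\,s_\rho,\qquad\text{where $\xi$ and $\rho$ are read from }\lambda_i(A).
\]
For $\omega\in\Omega$, define $\Phi_\omega\colon\ZZ^d\to G$ by
\[
\Phi_\omega(0)=0,\qquad \Phi_\omega(u+\ee_i)-\Phi_\omega(u)=E_i(\omega(u)).
\]
This is consistent by item 1 of Proposition \ref{prop:simulation}, and $\Phi_\omega(u)=\sum_i\Phi_\omega(u_i\ee_i)$. We abbreviate $\Phi_{\omega_z}$ to $\Phi_z$.

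\begin{definition}[The deformed system]
For $\omega\in\Omega$ and $p\in G$, let $[\omega,p]$ be the set of points $\Phi_\omega(u)-p$, $u\in\ZZ^d$, each marked with its symbol $\omega(u)$. Let $X_G$ be the space of these marked sets, with the action $T^t[\omega,p]=[\omega,p+t]$.
\end{definition}

For $G=\ZZ^d$ we write a blank at the unoccupied sites, so that $X_G$ is a subshift. For $G=\RR^d$ we attach to each point marked $A$ the parallelepiped
\[
P(A)=\Big\{\sum_i t_iE_i(A):t\in[0,1)^d\Big\}.
\]
We shall see that these cells partition $\RR^d$, so that $X_G$ is a tiling space.

For a locally constant function $f$ on $\OO^d$ and a continuous compactly supported function $\psi$ on $G$, define the \emph{test function}
\[
F_{f,\psi}([\omega,p])=\sum_{u\in\ZZ^d}f(\pi(\omega)+u)\,\psi\big(p-\Phi_\omega(u)\big).
\]

\begin{proposition}\label{prop:deformation}
The following hold.
\begin{enumerate}
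\item $X_G$ is defined by a finite list of allowed neighbourhoods. In particular, $X_{\ZZ^d}$ is an SFT.
\item $X_G$ is minimal and uniquely ergodic. Its invariant measure $\nu$ is the image of $\delta\,dm(z)\,dp$ restricted to $\{(z,p):p\in P(\omega_z(0))\}$, where $\delta>0$ is a normalizing constant.
\item The test functions are bounded, and they span a dense subspace of $L^q(\nu)$ for $1\leq q<\infty$.
\end{enumerate}
\end{proposition}

The spectrum of $X_G$ is governed by the \emph{twisted correlations}
\[
c_u(\theta;f,g)=\int f(z+u)\,\overline{g(z)}\,e\big(-\theta\cdot\Phi_z(u)\big)\,dm(z),\qquad u\in\ZZ^d,\ \theta\in\widehat G.
\]
Put $\gamma(\theta)=\min_\rho|1+e(\theta\cdot s_\rho)|/2$. This function is continuous. Since the $s_\rho$ generate a dense subgroup, $\gamma(\theta)<1$ for $\theta\neq0$. The main estimate is the following.

\begin{lemma}\label{lem:twisted}
Let $n=\|u\|$ be larger than a constant depending only on $d$. Suppose that $|f|,|g|\leq1$, and that $f$ and $g$ depend only on $z\bmod2^N$, where $2^N\leq n^2$. Then
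\[
|c_u(\theta;f,g)|\leq\gamma(\theta)^{\lfloor2^{-r-1}\sqrt n\rfloor}+n\,2^{-\sqrt n}.
\]
\end{lemma}

Hence, for locally constant $f$ and $g$, the series
\[
Q_\theta(f,g)=\sum_{u\in\ZZ^d}c_u(\theta;f,g)
\]
converges absolutely and uniformly on compact subsets of $\widehat G\setminus\{0\}$. The next two lemmas identify it as a spectral density and show that its rank is infinite.

\begin{lemma}\label{lem:density}
On $\widehat G\setminus\{0\}$, the spectral measure of the pair $F_{f,\psi},F_{g,\psi}$ equals
$\delta\,|\widehat\psi(\theta)|^2\,Q_\theta(f,g)\,d\theta$.
\end{lemma}

\begin{lemma}\label{lem:rank}
For every compact $K\subset\widehat G\setminus\{0\}$ and every $b\geq1$, there are locally constant functions $f_1,\dots,f_{2^b}$ such that the matrix $(Q_\theta(f_j,f_{j'}))_{j,j'}$ is invertible for all $\theta\in K$.
\end{lemma}

Mixing of higher order does not follow formally from the spectrum. For it we use that changing one digit translates everything on one side of a hyperplane and leaves the other side in place.

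\begin{lemma}\label{lem:splitting}
Let $q\geq2$. Consider a sequence of tuples $(t_1,\dots,t_q)\in G^q$ whose diameters tend to infinity, and along which the law of $(T^{t_1}x,\dots,T^{t_q}x)$ converges to a measure $\zeta$. Then there is a partition of $\{1,\dots,q\}$ into non-empty sets $S$ and $S'$ such that, for every $t\in G$, the measure $\zeta$ is preserved by applying $T^t$ to the coordinates in $S'$ and the identity to those in $S$.
\end{lemma}

We now deduce the results of the introduction from these statements.

\begin{proof}[Proof of Theorems \ref{thm:lattice} and \ref{thm:tilings}]
By Proposition \ref{prop:deformation}, only the spectrum and the mixing properties of $(X_G,\nu)$ remain to be established.

Let $F$ be a test function. The spectral measure of $F-\int F\,d\nu$ is absolutely continuous away from $0$ by Lemma \ref{lem:density}, and it has no atom at $0$ by ergodicity. The vectors with absolutely continuous spectral measure form a closed subspace, which is therefore all of $L^2_0(\nu)$. The spectral theorem gives a decomposition
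\[
L_0^2(\nu)=\int^{\oplus}_{\widehat G}H_\theta\,d\theta,
\]
in which the density of $\varsigma_{F,F'}$ is $\langle F(\theta),F'(\theta)\rangle$.

Fix $\psi\neq0$. Its Fourier transform is real analytic, and so is non-zero almost everywhere. By Lemmas \ref{lem:density} and \ref{lem:rank}, for almost every $\theta\in K$ the space $H_\theta$ contains $2^b$ vectors with invertible Gram matrix. Since $K$ and $b$ are arbitrary, $\dim H_\theta=\infty$ almost everywhere. This is countable Lebesgue spectrum. By the Riemann--Lebesgue lemma the action is mixing, so its diagonal action on every finite power of $(X_G,\nu)$ is ergodic.

We prove mixing for $q$ points by induction on $q$, the case $q=1$ being trivial. Let $\zeta$ be a limit of joint laws along a sequence with $\min_{a\neq b}\|t_a-t_b\|\to\infty$, and take $S,S'$ from Lemma \ref{lem:splitting}. By induction, the marginals of $\zeta$ on $X_G^S$ and $X_G^{S'}$ are product measures. Let $U$ and $V$ be continuous functions on these two spaces. The integral $\int U\otimes V\,d\zeta$ does not change when $V$ is replaced by its average under the diagonal action over a large cube of $G$. These averages converge in $L^2$ to $\int V\,d\nu^{\otimes S'}$. Hence $\zeta=\nu^{\otimes q}$.
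\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:potential}]
Recode $X_{\ZZ^d}$ as a nearest-neighbour SFT over an alphabet $\mathcal B$. Let $\varphi(x)$ be the number of $i$ for which $(x(0),x(\ee_i))$ is forbidden in direction $i$. An invariant measure satisfies $\int\varphi\,d\mu=0$ exactly when it is carried by the SFT, that is, when $\mu=\nu$. If $\mu_\beta$ maximizes $h(\mu)-\beta\int\varphi\,d\mu$, comparison with $\nu$ gives $\int\varphi\,d\mu_\beta\leq\beta^{-1}\log|\mathcal B|$. So every accumulation point as $\beta\to\infty$ equals $\nu$.
\end{proof}

\section{The detailed construction}

\subsection{The one-dimensional sequence}

\begin{proof}[Proof of Lemma \ref{lem:independence}]
After translating $z$, we may assume that $I$ starts at $0$. Fix a level $j$ with $k\leq j<h_k$, and condition on $z\bmod\ell_j$. The integer $B$ with binary digits $z[h_j],\dots,z[h_{j+1}-1]$ is then uniform modulo $2^{n_j}$.

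Since $|I|\leq\ell_j$, the set $z+I$ meets at most two blocks of length $\ell_j$, whose numbers are $B$ and $B+1$. Moreover, there is a threshold $\iota_0$, determined by the conditioning, such that its points of level $j$ have distinct indices $\geq\iota_0$ in the first block and distinct indices $<\iota_0$ in the second. Their digits are thus distinct coordinates of the vector
\[
\big(\text{digits of $B+1$ at positions}<\iota_0,\quad \text{digits of $B$ at positions}\geq\iota_0\big)\in\{0,1\}^{n_j}.
\]
This vector determines $B$, so it is uniformly distributed.

We have shown that the digits of level $j$ in the window are independent and uniform given $z\bmod\ell_j$. The digits of all lower levels are functions of $z\bmod\ell_j$. Applying this successively to $j=k,\dots,h_k-1$ proves the lemma.
\end{proof}

The next identities will allow us to enforce the labels locally.

\begin{lemma}\label{lem:identities}
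Let $z$ have level $k<\infty$. Then
\begin{enumerate}
\item $\kappa(z)=\max\{\alpha(z),\ \kappa(z-2^{k+1})\,\xi(z-2^{k+1})\}$;
\item $\xi(z+\ell_k)\equiv\xi(z)+\kappa(z)\pmod2$;
\item if $k\geq1$, then $\alpha(z)=\alpha(z-2^{k-1})\,\kappa(z-3\cdot2^{k-1})\,\xi(z-3\cdot2^{k-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items 1 and 2 are the rules for adding $1$ in binary. For item 3, put $z_0=z-2^k$. We have $\alpha(z)=1$ exactly when $\ell_k$ divides $z_0$. The first factor on the right equals $1$ exactly when $\ell_{k-1}$ divides $z_0$. In that case $z_0-2^{k-1}$ is the last point of level $k-1$ in its block. The product of the other two factors is then $1$ exactly when the number of that block is $-1$ modulo $2^{n_{k-1}}$, that is, when $\ell_k$ divides $z_0$.
\end{proof}

\subsection{The deformed system}

Extend each map $u_i\mapsto\Phi_\omega(u_i\ee_i)$ to $\RR$ by linear interpolation, and extend $\Phi_\omega$ to $\RR^d$ as their sum. Then $\Phi_\omega(t)-2d\,t$ is $d$-Lipschitz, so
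\begin{equation}\label{eq:bilip}
d\,\|t-t'\|\leq\|\Phi_\omega(t)-\Phi_\omega(t')\|\leq3d\,\|t-t'\|.
\end{equation}
By the contraction principle $\Phi_\omega$ is onto, and hence a homeomorphism of $\RR^d$. It maps $u+[0,1)^d$ onto the cell $\Phi_\omega(u)+P(\omega(u))$. These cells therefore partition $\RR^d$.

\begin{proof}[Proof of Proposition \ref{prop:deformation}]
\emph{Item 1.} Fix $R_0$ large compared with $d$ and with the range of the rules of $\Omega$. Allow the marked $R_0$-neighbourhoods of points that occur in elements of $X_G$. By \eqref{eq:bilip} there are finitely many of them up to translation. In the lattice case, also forbid a blank cube of side $R_0$.

Let $V$ be a non-empty marked set all of whose neighbourhoods are allowed. For $y\in V$ marked $A$, put $S_i(y)=y+E_i(A)$. The following facts concern bounded neighbourhoods and hold in $X_G$, so they hold in $V$:
\begin{itemize}
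\item $S_i(y)\in V$, and each point of $V$ has exactly one preimage under $S_i$;
\item $S_iS_j=S_jS_i$;
\item the cell $y+P(A)$ contains no point of $V$ other than $y$.
\end{itemize}
Thus the $S_i$ generate an action $(S^u)_{u\in\ZZ^d}$ on $V$. Fix $y_0\in V$, and let $\omega(u)$ be the mark of $S^uy_0$. The configuration $\omega$ obeys the local rules of $\Omega$, and $S^uy_0=y_0+\Phi_\omega(u)$. The cells of these points cover $\RR^d$, so $V$ has no other points. Hence $V=[\omega,-y_0]$.

\emph{Item 2.} The same reconstruction identifies $X_G$ with the quotient of $\Omega\times G$ by the $\ZZ^d$-action
\[
\Theta^u(\omega,p)=\big(\sigma^u\omega,\ p-\Phi_\omega(u)\big).
\]
The set $D=\{(\omega,p):p\in P(\omega(0))\}$ is a relatively compact Borel fundamental domain. The orbit of $[\omega,p]$ contains all the points $[\sigma^u\omega,p']$, so it is dense by minimality of $\Omega$.

Finite $T$-invariant measures on $X_G$ correspond, by lifting and by restriction to $D$, to locally finite measures on $\Omega\times G$ that are invariant under $\Theta$ and under translations of $p$. Translation invariance means that the measure has the form $\eta\otimes dp$. Such a measure is $\Theta$-invariant exactly when $\eta$ is $\sigma$-invariant, that is, when $\eta$ is a multiple of $m$. This proves item 2. It also gives the unfolding formula
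\begin{equation}\label{eq:unfold}
\int\sum_uH\circ\Theta^u\,d\nu=\delta\iint H\,dm\,dp
\end{equation}
for integrable $H$.

\emph{Item 3.} Let $C\subset G$ be a cube that contains a neighbourhood of each set $P(A)\cap G$. If $H$ vanishes outside $\Omega\times C$, then by \eqref{eq:bilip} the sum $\sum_uH\circ\Theta^u$ has a bounded number of non-zero terms at each point. Taking $C$ large shows that the test functions are bounded. Together with \eqref{eq:unfold}, it also shows that $H\mapsto\sum_uH\circ\Theta^u$ is a bounded operator from $L^q(\OO^d\times C)$ to $L^q(\nu)$. This operator is onto, since $F$ is the image of $F\mathbf 1_D$. The products $f\otimes\psi$ span a dense subspace of its domain, and their images are the test functions.
\end{proof}

\section{Analysis of the correlations}

\begin{proof}[Proof of Lemma \ref{lem:twisted}]
Choose $i$ with $|u_i|=n$, and $k$ with $\sqrt n\leq2^k<2\sqrt n$. By \eqref{eq:growth},
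\[
\ell_k\geq n^2\qquad\text{and}\qquad\ell_k\geq2^{\sqrt n},
\]
and $h_k\geq k+r$ when $n$ is large. Let $I$ be the integer interval $[0,u_i)$ or $[u_i,0)$, according to the sign of $u_i$. Then
\[
\Phi_z(u_i\ee_i)=2d\,u_i\ee_i\pm\sum_{x\in I}\xi(z_i+x)\,s_{\rho(z_i+x)}.
\]
Condition on $z_i\bmod\ell_k$ and on the other coordinates of $z$. This fixes $f(z+u)\overline{g(z)}$, because $2^N$ divides $\ell_k$. It also fixes the contributions to $\Phi_z(u)$ of the other directions and of the levels below $k$.

The event that $v(z_i+x)\geq h_k$ for some $x\in I$ has probability at most $n/\ell_k\leq n2^{-\sqrt n}$. Outside this event, Lemma \ref{lem:independence} bounds the modulus of the conditional expectation of the integrand by
\[
\prod_{x\in I,\ v(z_i+x)\geq k}\frac{|1+e(\theta\cdot s_{\rho(z_i+x)})|}{2}.
\]
Choose $j\in[k,k+r)$ whose residue modulo $r$ attains the minimum defining $\gamma(\theta)$. The points of level $j$ form a progression with difference $2^{j+1}\leq2^{r+1}\sqrt n$. Hence at least $\lfloor2^{-r-1}\sqrt n\rfloor$ factors equal $\gamma(\theta)$, and the others are at most $1$.
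\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:density}]
Write $F=F_{f,\psi}$ and $F'=F_{g,\psi}$, and put
\[
\Psi(t)=\int\psi(p+t)\overline{\psi(p)}\,dp=\int|\widehat\psi(\theta)|^2e(\theta\cdot t)\,d\theta.
\]
By \eqref{eq:unfold},
\[
\langle F\circ T^t,F'\rangle=\delta\sum_u\int f(z+u)\overline{g(z)}\,\Psi\big(t-\Phi_z(u)\big)\,dm(z).
\]
Since $\Psi$ has compact support, \eqref{eq:bilip} shows that $\sum_u|\Psi(t-\Phi_z(u))|$ is bounded uniformly in $t$ and $z$.

Let $\chi$ be smooth with compact support in $\widehat G\setminus\{0\}$. Write $\chi(\theta)=\int w(t)e(\theta\cdot t)\,dt$ with $w\in L^1(G)$. Fubini's theorem gives
\[
\int\chi\,d\varsigma_{F,F'}=\int w(t)\langle F\circ T^t,F'\rangle\,dt
=\delta\sum_u\int\chi(\theta)\,|\widehat\psi(\theta)|^2\,c_u(\theta;f,g)\,d\theta.
\]
By Lemma \ref{lem:twisted} we may sum under the integral sign. Such functions $\chi$ determine a measure on $\widehat G\setminus\{0\}$, so the lemma follows.
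\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rank}]
Take $N\geq2b$ large, and let $f_j$ be the indicator function of $j2^{N-b}\ee_1+(2^N\OO)^d$, for $1\leq j\leq 2^b$. These sets are disjoint and have measure $2^{-Nd}$. So the terms with $u=0$ contribute $2^{-Nd}$ times the identity matrix.

If $u\neq0$ and $c_u(\theta;f_j,f_{j'})\neq0$, then $u\in2^{N-b}\ZZ^d$. In that case $\|u\|^2\geq2^N$, and Lemma \ref{lem:twisted} applies. There are therefore constants $C,c>0$, depending only on $K$ and $d$, such that these terms contribute at most
\[
\sum_{\|u\|\geq2^{N-b}}C\exp\big(-c\sqrt{\|u\|}\big)=o(2^{-Nd})\qquad(N\to\infty)
\]
to each entry. Hence $2^{Nd}(Q_\theta(f_j,f_{j'}))_{j,j'}$ tends to the identity, uniformly on $K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:splitting}]
We first choose the partition. The vector $\Phi_\omega(n\ee_i)/n$ is the average of $E_i(\omega(u))$ over a cube of side $|n|$, because $E_i(\omega(u))$ depends only on $u_i$. By unique ergodicity it converges uniformly in $\omega$. So there is a linear map $\Lambda$ with
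\begin{equation}\label{eq:linear}
\sup_\omega\|\Phi_\omega(u)-\Lambda u\|=o(\|u\|),
\end{equation}
and $\Lambda$ is invertible by \eqref{eq:bilip}.

Let $R\to\infty$ be the diameter of the tuple. Along a subsequence, $\Lambda^{-1}(t_a-t_1)/R$ converges to a vector $y_a$ for each $a$. These vectors are not all equal, so they differ in some coordinate $i$. Translating all the $t_a$ together does not change the joint law. We may therefore recentre at an index for which $y_{a,i}$ is smallest, so that
\[
\Lambda^{-1}t_a/R\to y_a\qquad\text{and}\qquad\min_ay_{a,i}=0.
\]
Let $S=\{a:y_{a,i}=0\}$, let $S'$ be its complement, and put $3\varepsilon=\min_{a\in S'}y_{a,i}>0$.

Fix $\rho\in\ZZ/r\ZZ$ and test functions $F_a=F_{f_a,\psi_a}$. We claim that
\begin{equation}\label{eq:shift}
\int\prod_{a\in S}F_a\circ T^{t_a}\,\Big(\prod_{a\in S'}F_a\circ T^{t_a+s_\rho}-\prod_{a\in S'}F_a\circ T^{t_a}\Big)\,d\nu\longrightarrow0.
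\end{equation}
Use the coordinates $(z,p)$ of Proposition \ref{prop:deformation}, in which $p$ is bounded. By \eqref{eq:bilip} and \eqref{eq:linear}, all non-zero terms in the sums defining $F_a\circ T^{t_a}$ and $F_a\circ T^{t_a+s_\rho}$ have $u$ in a cube $U_a$ with centre $Ry_a$ and side $o(R)$. This cube can be chosen independently of $(z,p)$. Let $I$ be an interval of $O(R)$ integers that contains $0$ and the $i$th projections of all the $U_a$.

Choose $k$ with $\sqrt R\leq2^k<2\sqrt R$, so that $\ell_k\geq R^2$. The event that $v(z_i+x)\geq h_k$ for some $x\in I$ has $\nu$-probability $O(1/R)$, and we discard it. Let $j\in[k,k+r)$ be congruent to $\rho$, and put
\[
J=\{x\in\ZZ:\ \varepsilon R<x<2\varepsilon R,\ v(z_i+x)=j\},\qquad Y=\sum_{x\in J}\xi(z_i+x).
\]
Then $|J|\geq c\sqrt R$ for some constant $c>0$ and all large $R$.

Condition on the coordinates of $z$ other than $z_i$, on $z_i\bmod\ell_k$, on the digits $\xi(z_i+x)$ for $x\in I\setminus J$, and on $p$. Since $0\notin J$, the constraint $p\in P(\omega_z(0))$ involves only these data. By Lemma \ref{lem:independence}, $Y$ is conditionally binomial with parameters $|J|$ and $1/2$.

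For $a\in S$ and $u\in U_a$, the vector $\Phi_z(u)$ is fixed by the conditioning. For $a\in S'$ and $u\in U_a$, it equals $\Phi'(u)+Ys_\rho$, where $\Phi'(u)$ is fixed by the conditioning. The first product in \eqref{eq:shift} is therefore conditionally constant, and the bracket equals $H(Y-1)-H(Y)$, where
\[
H(y)=\prod_{a\in S'}\ \sum_{u\in U_a}f_a(z+u)\,\psi_a\big(p+t_a-\Phi'(u)-ys_\rho\big).
\]
For large $R$ the function $H$ is determined by the conditioning, and by \eqref{eq:bilip} it is bounded independently of $R$. The total variation distance between the laws of $Y$ and $Y-1$ is $O(|J|^{-1/2})$. This proves \eqref{eq:shift}.

By multilinearity, H\"older's inequality and item 3 of Proposition \ref{prop:deformation}, \eqref{eq:shift} extends to all continuous $F_a$. So $\zeta$ has the required invariance for $t=s_\rho$. The set of $t$ for which this invariance holds is a closed subgroup of $G$. It contains every $s_\rho$, and hence equals $G$.
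\end{proof}

\section{Results on local rules}

It remains to prove Proposition \ref{prop:simulation}. We first give explicit rules in the plane. Then we pass to dimension $d$ and remove the configurations that obstruct minimality.

\subsection{The planar rules}

A \emph{line} is a row or a column. The rows of level $k$ will check the labels of the columns of level $k$, and conversely. A \emph{record} consists of a column label and a row label in $\mathcal L$, a \emph{type} $\tau\in\{-2,-1,0,1,2\}$, and four bits $a,b,a^*,b^*$.

The intended values at a site with coordinates $(x,y)\in\OO^2\setminus\{(0,0)\}$ are as follows. The \emph{canonical type} is $v(x)-v(y)$, truncated to $[-2,2]$. The \emph{canonical bits} are zero unless $v(x)=v(y)=k\geq1$. In that case, with $\Delta=2^{k+1}$, they are
\begin{equation}\label{eq:bits}
a(x,y)=(\xi+\kappa)\big(x-\iota(y)\Delta\big)\bmod2,\qquad b(x,y)=a(x,y-\Delta),
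\end{equation}
together with $a^*(x,y)=a(y,x)$ and $b^*(x,y)=b(y,x)$.

A symbol consists of a record and, on each of the four sides of the site, a list of eight records. Adjacent symbols must have the same list on their common side. Let $\mathcal W$ be the SFT defined by this condition, the rules below, and their transposes. The transpose of a rule exchanges rows with columns, $\tau$ with $-\tau$, and starred with unstarred bits.

\begin{enumerate}
\item[(R1)] The column label is constant along each column, and its residue in $\ZZ/\ell_1\ZZ$ increases by $1$ from one column to the next. A line is called \emph{odd} or \emph{even} according to its residue. An odd column has the canonical label determined by its residue, and each of its sites has the canonical type determined by the two residues there. The four bits vanish unless $\tau=0$ and both lines are even.
\item[(R2)] A row \emph{sees} those of its sites where $\tau\geq-1$. At a site that it does not see, the left and right lists are equal. At a site that it sees, the right list is obtained from the left list by appending the record of the site and deleting the oldest entry.
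\end{enumerate}
The remaining rules apply at each site seen by an even row. Number the entries of the right list backwards, from $0$ for the present site to $7$ for the oldest. A subscript refers to an entry, and $\rho,\alpha,\kappa,\xi$ are read from its \emph{column} label.
\begin{enumerate}
\item[(R3)] The word $(\tau_7,\dots,\tau_0)$ is a cyclic shift of $(-1,0,-1,1,-1,0,-1,2)$. If $\tau_0=-1$ and $\alpha_0=1$, then $\tau_1=2$.
\item[(R4)] If $\tau_0=0$, then $\rho_0=\rho_1+1$, \ $\alpha_0=\alpha_1\kappa_3\xi_3$, \ and $\kappa_0=\max\{\alpha_0,\kappa_4\xi_4\}$.
\item[(R5)] Suppose $\tau_0=0$. Then $b_0^*=a_4^*$. If the start flag of the row is $0$, then $a_0=b_4$. If it is $1$, then $b_4=\xi_0$ and $a_0\equiv\xi_0+\kappa_0\pmod 2$.
\end{enumerate}

\begin{lemma}\label{lem:planar}
There is a continuous equivariant map $\pi_2\colon\mathcal W\to\OO^2$ with the following properties. Give the site $u$ of $w\in\mathcal W$ the coordinates $\pi_2(w)+u$.
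\begin{enumerate}
\item Each line with non-zero coordinate has its canonical label. Each site with coordinates other than $(0,0)$ has its canonical type and bits.
\item The first coordinate of $\pi_2(w)$ is a function of the sequence of column labels, and the second is the same function of the sequence of row labels.
\item Each point of $\OO_*^2$ has exactly one preimage.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $w\in\mathcal W$. We prove the following statement by induction on $k$.
\begin{quote}
There is a unique $z^{(k)}\in(\ZZ/\ell_{k+1}\ZZ)^2$ such that, in the coordinates $z^{(k)}+u$, every line of level at most $k$ has its canonical label, and every site on such a line has its canonical type and bits.
\end{quote}
For $k=0$ this is (R1). Let $k\geq1$, and use the coordinates modulo $\ell_k$ given by $z^{(k-1)}$.

\emph{Types.} Consider a row of level $k$. It is even. By induction, it does not see the columns of level at most $k-2$, and it sees those of level $k-1$, with type $-1$. In particular it sees infinitely many sites to the left, so its lists consist of the records of the last eight sites seen.

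Between two consecutive columns of level $k-1$ there is exactly one multiple of $2^k$. By (R3), two consecutive seen sites cannot both have type $-1$. So the row sees that multiple, and $\tau\geq0$ there. The row thus sees exactly the multiples of $2^{k-1}$. By the transposed argument, $\tau\leq0$ wherever a column of level $k$ meets a row of level at least $k$. Hence $\tau=0$ where two lines of level $k$ cross.

By (R3), along our row the multiples of $2^{k+1}$ have types $1$ and $2$ alternately. The second part of (R3) gives type $2$ at the multiples of $\ell_{k-1}$. Since $2^{k+2}$ divides $\ell_{k-1}$ by \eqref{eq:growth}, all types on the row are canonical. The same holds for columns of level $k$.

\emph{Labels and bits.} By (R4) and item 3 of Lemma \ref{lem:identities}, the entries $\rho$ and $\alpha$ are canonical on the lines of level $k$. Write $\tilde\xi(x)$ and $\tilde\kappa(x)$ for the digit and carry actually present on a column $x$ of level $k$. By (R4), $\tilde\kappa(x)$ is the product of the preceding digits of level $k$ in the block of $x$.

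Put $\Delta=2^{k+1}$, and consider the crossings $(x,y)$ of two lines of level $k$. The transpose of (R5) gives $b(x,y)=a(x,y-\Delta)$. Then (R5) gives
\[
\begin{array}{ll}
a(x,y)=a(x-\Delta,y-\Delta)&\text{if }\iota(y)\neq0,\\[2pt]
a(x,y)\equiv\tilde\xi(x)+\tilde\kappa(x)\ \text{ and }\ \tilde\xi(x)=a(x-\Delta,y-\Delta)&\text{if }\iota(y)=0.
\end{array}
\]
Following a diagonal for $n_k$ steps from a row of index $0$, and using $n_k\Delta=\ell_k$, we obtain
\[
\tilde\xi(x+\ell_k)\equiv\tilde\xi(x)+\tilde\kappa(x)\pmod2.
\]
So the numbers written in consecutive blocks increase by $1$ modulo $2^{n_k}=\ell_{k+1}/\ell_k$. There is therefore exactly one lift of the first coordinate of $z^{(k-1)}$ to $\ZZ/\ell_{k+1}\ZZ$ that makes these digits, and hence the carries, canonical. The second coordinate is treated in the same way. The displayed relations now give \eqref{eq:bits}, and the bits at the other sites of these lines vanish by (R1). This completes the induction.

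The residues $z^{(k)}$ are compatible and define $\pi_2(w)$. For each $k$, the sets on which $z^{(k)}$ is constant are closed and form a finite partition of $\mathcal W$, so $\pi_2$ is continuous. Uniqueness gives equivariance. Item 1 has been proved. Item 2 holds because each lift was read from the labels in the corresponding direction.

Finally, let $z\in\OO_*^2$. Every line then has finite level, so item 1 and (R2) determine all records and lists of a preimage. Conversely, the canonical records and their lists satisfy the rules. Rules (R1)--(R3) follow from the definitions and \eqref{eq:growth}. Rule (R4) follows from items 1 and 3 of Lemma \ref{lem:identities}, and (R5) from item 2 of that lemma and \eqref{eq:bits}.
\end{proof}

\subsection{Minimality}

\begin{proof}[Proof of Proposition \ref{prop:simulation}]
Define an SFT $\Omega^+$ on $\ZZ^d$ with one layer for each pair $i<j$. The layer $(i,j)$ depends only on $(u_i,u_j)$, and as a function of these variables it belongs to $\mathcal W$. We require that all layers involving the coordinate $i$ give it the same label, which we call $\lambda_i$. By item 2 of Lemma \ref{lem:planar}, the maps $\pi_2$ of the layers fit together into a continuous equivariant map $\pi\colon\Omega^+\to\OO^d$. Items 1 and 2 of the proposition hold for $\Omega^+$.

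Call a symbol \emph{persistent} if, for every $N$, it equals $\omega_z(0)$ for some $z\in\OO_*^d\cap(2^N\OO)^d$. Since the alphabet is finite, there is $N_0$ such that $\omega_z(0)$ is persistent for all $z\in\OO_*^d\cap(2^{N_0}\OO)^d$. Put
\[
\Omega=\big\{\omega\in\Omega^+:\ \omega(u)\text{ is persistent whenever }\pi(\omega)+u\equiv0\bmod2^{N_0}\big\}.
\]
This is an SFT, because $\pi\bmod2^{N_0}$ depends on finitely many sites. It contains every $\omega_z$, so $\pi(\Omega)=\OO^d$. Every non-empty closed invariant subset of $\Omega$ projects onto $\OO^d$, and so contains every $\omega_z$. It therefore suffices to show that the points $\omega_z$ are dense in $\Omega$.

Let $\omega\in\Omega$ and $z=\pi(\omega)$. After a translation, there is a set $\mathcal E\subset\{1,\dots,d\}$ such that $z_i=0$ for $i\in\mathcal E$ and $z_i\in\OO_*$ for $i\notin\mathcal E$. In each layer, call the lines $u_i=0$ with $i\in\mathcal E$ \emph{exceptional}, and the other lines \emph{ordinary}. Fix a cube $W=[-R,R]^d$.

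Ordinary lines have finite level. Hence there is a larger cube $W^+$ such that the lists of $\omega$ on ordinary lines within $W$ contain only records of sites of $W^+$. Let $k$ bound the levels of the ordinary lines meeting $W^+$, and put $N=\max\{N_0,h_{k+1}\}$. Choose $u^*\in\ZZ^d$ with
\[
z+u^*\equiv0\bmod2^N\qquad\text{and}\qquad u_i^*=0\ \text{ for }i\in\mathcal E.
\]
The symbol $\omega(u^*)$ is persistent. Choose $N'\geq N$ with $2^{N'-2}>R+\|u^*\|$, and then $z^*\in\OO_*^d\cap(2^{N'}\OO)^d$ with $\omega_{z^*}(0)=\omega(u^*)$. Let $\omega'=\omega_{z^*-u^*}$. Then
\[
\pi(\omega')\equiv\pi(\omega)\bmod2^N\qquad\text{and}\qquad\omega'(u^*)=\omega(u^*).
\]
We check that $\omega'=\omega$ on $W$, one layer at a time.

By Lemma \ref{lem:planar} and the choice of $N$, the ordinary lines meeting $W^+$ have the same labels in both configurations, and their sites have the same types and bits. Each exceptional line passes through the projection of $u^*$, so its label is the same as well. If two exceptional lines cross, they do so at that projection, where the symbols agree. Thus all records in $W^+$ agree, and so do the lists on ordinary lines within $W$.

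It remains to compare the lists on an exceptional line $u_i=0$, in a layer whose other coordinate is $j$. Consider its sites with
\[
0<|u_j-u_j^*|\leq R+\|u^*\|.
\]
In $\omega$, the line has infinite level and the lines crossing it at these sites have finite level. In $\omega'$, the line has level at least $N'$ and the crossing lines have level less than $N'-2$. In neither configuration does it see these sites. By (R2), its lists within $W$ are copies of the lists on the two corresponding sides of the symbol at $u^*$, so they agree.

Hence $\omega'=\omega$ on $W$. Since $R$ is arbitrary, the points $\omega_z$ are dense and $\Omega$ is minimal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFY} N. \'Alvarez, V. Becher, P. A. Ferrari and S. A. Yuhjtman, Perfect necklaces, \emph{Adv. in Appl. Math.} 80 (2016).

\bibitem{AS} N. Aubrun and M. Sablik, Simulation of effective subshifts by two-dimensional subshifts of finite type, \emph{Acta Appl. Math.} 126 (2013).

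\bibitem{BBDT} S. Barbieri, R. Bissacot, G. Dalle Vedove and Ph. Thieullen, Zero-temperature chaos in bidimensional models with finite-range potentials, arXiv:2208.10346.

\bibitem{BR} D. Berend and C. Radin, Are there chaotic tilings?, \emph{Comm. Math. Phys.} 152 (1993).

\bibitem{CGPV} A. Callard, P. Guillon, L. Paviet Salomon and P. Vanier, Pimp my fixpoint: sofic realization of multidimensional substitution-based shift spaces, arXiv:2609.28207.

\bibitem{CH} J.-R. Chazottes and M. Hochman, On the zero-temperature limit of Gibbs states, \emph{Comm. Math. Phys.} 297 (2010).

\bibitem{CS} A. Clark and L. Sadun, When shape matters: deformations of tiling spaces, \emph{Ergodic Theory Dynam. Systems} 26 (2006).

\bibitem{DK} F. M. Dekking and M. Keane, Mixing properties of substitutions, \emph{Z. Wahrsch. Verw. Gebiete} 42 (1978).

\bibitem{delaRue} T. de la Rue, L'ergodicit\'e induit un type spectral maximal \'equivalent \`a la mesure de Lebesgue, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 34 (1998).

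\bibitem{DR} B. Durand and A. Romashchenko, The expressiveness of quasiperiodic and minimal shifts of finite type, \emph{Ergodic Theory Dynam. Systems} 41 (2021).

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012).

\bibitem{Fayad} B. Fayad, Analytic mixing reparametrizations of irrational flows, \emph{Ergodic Theory Dynam. Systems} 22 (2002).

\bibitem{FFK} B. Fayad, G. Forni and A. Kanigowski, Lebesgue spectrum of countable multiplicity for conservative flows on the torus, \emph{J. Amer. Math. Soc.} 34 (2021).

\bibitem{Frank} N. P. Frank, Substitution sequences in $\ZZ^d$ with a non-simple Lebesgue component in the spectrum, \emph{Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem{FO} N. A. Friedman and D. S. Ornstein, Ergodic transformations induce mixing transformations, \emph{Adv. Math.} 10 (1973).

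\bibitem{GS} S. Gangloff and M. Sablik, Quantified block gluing for multidimensional subshifts of finite type: aperiodicity and entropy, \emph{J. Anal. Math.} 144 (2021).

\bibitem{HB} R. Hosemann and S. N. Bagchi, \emph{Direct Analysis of Diffraction by Matter}, North-Holland, 1962.

\bibitem{Ledrappier} F. Ledrappier, Un champ markovien peut \^etre d'entropie nulle et m\'elangeant, \emph{C. R. Acad. Sci. Paris} 287 (1978).

\bibitem{Mozes} S. Mozes, Tilings, substitution systems and dynamical systems generated by them, \emph{J. Anal. Math.} 53 (1989).

\bibitem{RadinBull} C. Radin, Global order from local sources, \emph{Bull. Amer. Math. Soc.} 25 (1991).

\bibitem{RadinRMP} C. Radin, Disordered ground states of classical lattice models, \emph{Rev. Math. Phys.} 3 (1991).

\bibitem{Robinson} R. M. Robinson, Undecidability and nonperiodicity for tilings of the plane, \emph{Invent. Math.} 12 (1971).

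\bibitem{Ruelle} D. Ruelle, Do turbulent crystals exist?, \emph{Physica A} 113 (1982).

\bibitem{Solomyak} B. Solomyak, Dynamics of self-similar tilings, \emph{Ergodic Theory Dynam. Systems} 17 (1997).

\end{thebibliography}

\end{document}
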